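\documentclass[10pt,english]{smfart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[french,english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate,url,xspace,smfthm}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}

\title[Exponential sums beyond the Weil range]{Complete exponential sums over a prime field beyond the Weil range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\alttitle{Sommes exponentielles compl\`etes sur un corps premier au-del\`a du domaine de Weil}

\begin{document}
\raggedbottom

\begin{abstract}
We bound the complete exponential sum of an arbitrary polynomial of degree
$1\leqslant d\leqslant p/2$ over $\F_p$ by $p(1-c\min\{1,p^2/d^4\})$, with an
absolute constant $c>0$. A fixed proportion is therefore saved for
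$d\leqslant K\sqrt p$, however large $K$ is, while Weil's estimate requires
$K<1$. As a consequence, the constant in Hua's inequality is lowered from
$\exp(d+o(d))$ to $\exp(O(\sqrt{d\log d}))$.
\end{abstract}
\begin{altabstract}
On majore la somme exponentielle compl\`ete d'un polyn\^ome quelconque de degr\'e
$1\leqslant d\leqslant p/2$ sur $\F_p$ par $p(1-c\min\{1,p^2/d^4\})$, o\`u $c>0$
est une constante absolue. On gagne donc une proportion fixe pour
$d\leqslant K\sqrt p$, quel que soit $K$, alors que l'estimation de Weil exige
$K<1$. Il en r\'esulte que la constante de l'in\'egalit\'e de Hua passe de
$\exp(d+o(d))$ \`a $\exp(O(\sqrt{d\log d}))$.
\end{altabstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Exponential sums and the range of Weil's estimate}
Put $e(z)=\exp(2\pi iz)$. The complete exponential sum of a polynomial
$f\in\Z[X]$ to a modulus $q\geqslant1$ is
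\[
 S(f;q)=\sum_{x=1}^q e\bigl(f(x)/q\bigr).
\]
When the modulus is a prime $p$, we regard $f$ as an element of $\F_p[X]$. If its
degree $d$ satisfies $1\leqslant d<p$, Weil's theorem
\cite{Weil}, \cite[Theorem~5.38]{LN} gives
\begin{equation}\label{eq:weil}
 |S(f;p)|\leqslant(d-1)\sqrt p.
\end{equation}
This holds for every polynomial, but it is empty once $d\geqslant\sqrt p+1$.

\subsubsection{}
Beyond that degree, the first question is whether there is any appreciable
cancellation at all. We measure it by
\begin{equation}\label{eq:eta}
 \eta(f)=1-\frac{|S(f;p)|}{p}.
\end{equation}
If $\eta(f)$ is small, most values of $f$ lie in an interval of residues whose
length is of order $p\sqrt{\eta(f)}$. Since $f$ takes each value at most $d$
times, this leads to the elementary bound
\begin{equation}\label{eq:elementary}
 \eta(f)\gg d^{-2}\qquad(1\leqslant d\leqslant p/2).
\end{equation}
Thus the saving guaranteed by \eqref{eq:weil} and \eqref{eq:elementary} is a
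constant for $d=\sqrt p/2$, and only of order $1/p$ for $d=2\sqrt p$. The problem
treated here is to remove this break, with no assumption on the shape of $f$.

\subsection{Arithmetic and combinatorial origins}
For $d\geqslant2$, let
\begin{equation}\label{eq:H}
 H(d)=\sup_{f,q}\frac{|S(f;q)|}{q^{1-1/d}},
\end{equation}
where $q\geqslant1$ and $f=a_0+a_1X+\cdots+a_dX^d\in\Z[X]$ are subject to
$\gcd(a_1,\ldots,a_d,q)=1$. The exponent $1-1/d$ was obtained by Hua in 1940
\cite{Hua}, and his inequality is a standard input for singular series in the
circle method. In 1977, Stechkin \cite{Stechkin} proved
\begin{equation}\label{eq:stechkin}
 H(d)\leqslant\exp\bigl(d+O(d/\log d)\bigr).
\end{equation}
The leading term has not changed since. The recent explicit estimate of Cochrane
\cite{Cochrane}, valid for $d<4.62\cdot10^{12}$ and for all $d$ under the Riemann
hypothesis, has the form $\exp(d+O(\log^2d))$. That term comes from the primes
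below $d^2$. For each of them one uses the trivial bound $p$, which exceeds
$p^{1-1/d}$ by the factor $p^{1/d}$, and the product of these factors is
$\exp(d+o(d))$.

The same range of primes is the difficult one in the polynomial Waring problem
\cite{CPR}. There one asks for the least integer $\gamma(f;p)$ such that every
element of $\F_p$ is a sum of exactly $\gamma(f;p)$ values of $f$. The
Cauchy--Davenport inequality gives $\gamma(f;p)\ll d$, and \eqref{eq:weil} does
much better, but only for $d<\sqrt p$.

\subsubsection{}
Over the real numbers, additive growth of the values of a function is obtained
from incidence geometry. Elekes, Nathanson and Ruzsa \cite{ENR} applied the
Szemer\'edi--Trotter theorem to the translates of the graph of a convex function.
They showed that the sum of a strictly convex sequence of $n$ numbers and any set
of $n$ numbers has $\gg n^{3/2}$ elements. An interval has a small sumset, so an
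analogous statement over $\F_p$ would prevent the values of $f$ from filling a
short interval. To be of use for \eqref{eq:eta}, it must apply to graphs whose
degree is comparable with $\sqrt p$ or larger, and it must depend well on that
degree.

\subsection{Bounds in large degree}
Strong estimates beyond the range of \eqref{eq:weil} are known for special
polynomials. For monomials, Heath-Brown and Konyagin \cite{HBK} obtained them by
Stepanov's method \cite{Stepanov}, and Bourgain, Glibichuk and Konyagin
\cite{BGK} reached the degrees $d\leqslant p^{1-\varepsilon}$ by sum-product
estimates. Polynomials with few terms were treated by Cochrane, Pinner and
Rosenhouse \cite{CPR} and by Bourgain \cite{Bourgain}, and polynomials of small
index by Wan and Wang \cite{WW}. All these arguments use the multiplicative
structure of the exponents.

\subsubsection{}
The problem of deciding which polynomials of degree at least $\sqrt p+1$ admit a
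nontrivial estimate is recorded in \cite[Problem~1]{WW}. For general polynomials,
Cochrane, Kydoniatis, Ostergaard, Spencer and Wilson \cite[\S5]{CKOSW} note the
absence of any good bound when $p<d^2$, and supply weak elementary ones.

We show that every nonconstant polynomial of degree $O(\sqrt p)$ saves a constant
proportion. For larger degrees the saving decreases polynomially, and it meets
\eqref{eq:elementary} only when $d$ is of the order of $p$.

\subsection{Main results}

\begin{theo}\label{thm:main}
Let $p$ be a prime, and let $f\in\F_p[X]$ have degree $d$ with
$1\leqslant d\leqslant p/2$. Then
\begin{equation}\label{eq:main}
 |S(f;p)|\leqslant p\left(1-2^{-31}\min\Bigl\{1,\frac{p^2}{d^4}\Bigr\}\right).
\end{equation}
\end{theo}

In particular, if $K\geqslant1$ and $d\leqslant K\sqrt p$, then
$\eta(f)\geqslant2^{-31}K^{-4}$. We have not tried to optimize the constant.
The theorem does not assert that $S(f;p)=o(p)$ in this range, and our method does
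not give that. The saving in \eqref{eq:main} is nevertheless enough to remove the
leading term of \eqref{eq:stechkin}.

\begin{theo}\label{thm:hua}
There is an absolute constant $C$ such that, for every $d\geqslant2$,
\begin{equation}\label{eq:hua}
 H(d)\leqslant\exp\bigl(C\sqrt{d\log d}\bigr).
\end{equation}
\end{theo}

The exact order of $H(d)$ remains open. Remark~\ref{rem:lower} gives the lower
bound $H(d)\geqslant d/\exp(1)$.

\subsubsection{}
Both theorems rest on an incidence estimate. For $f\in\F_p[X]$, a subset
$A\subset\F_p$ and $b\in\F_p$, put
\[
 \nu(A;b)=\#\{x\in\F_p: f(x)+b\in A\}.
\]

\begin{theo}\label{thm:incidence}
Let $f\in\F_p[X]$ have degree $d$ with $1\leqslant d<p$. Let $A\subset\F_p$ be
nonempty, and let $r>5\,\#A$ be an integer. Then
\begin{equation}\label{eq:incidence}
 \#\{b\in\F_p:\nu(A;b)\geqslant r\}\leqslant544\,\frac{d^2p\,(\#A)^2}{r^3}.
\end{equation}
\end{theo}

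In the following three corollaries, $f$ is as in Theorem~\ref{thm:incidence}. An
\emph{interval of length} $N$, where $1\leqslant N\leqslant p$, is the image in
$\F_p$ of $N$ consecutive integers.

\begin{coro}\label{cor:interval}
For every interval $I$ of length $N$, one has
\begin{equation}\label{eq:interval}
 \#\{x\in\F_p:f(x)\in I\}\leqslant\max\bigl\{10N,\ 13(d^2pN)^{1/3}\bigr\}.
\end{equation}
\end{coro}

\begin{proof}
Let $r$ be the left side, and suppose that $r>10N$. Let $B$ be the image of
$\{0,\ldots,N-1\}$, and put $A=I+B$. Then $\#A\leqslant2N$, and
$\nu(A;b)\geqslant r$ for each of the $N$ elements $b\in B$. By
\eqref{eq:incidence}, $r^3\leqslant2176\,d^2pN<13^3d^2pN$.
\end{proof}

\subsubsection{}
Taking $r=p$ gives the analogue of the theorem on convex sequences, with $p/d$ in
the place of the length of the sequence.

\begin{coro}\label{cor:sumset}
For every nonempty $B\subset\F_p$, one has
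\begin{equation}\label{eq:sumset}
 \#\bigl(f(\F_p)+B\bigr)\geqslant
 \min\Bigl\{\frac p5,\ \frac{p}{24d}\sqrt{\#B}\Bigr\}.
\end{equation}
\end{coro}

\begin{proof}
Put $A=f(\F_p)+B$, so that $\nu(A;b)=p$ for all $b\in B$. If $\#A<p/5$, then
\eqref{eq:incidence} gives $\#B\leqslant544\,d^2(\#A)^2/p^2$, and $544<24^2$.
\end{proof}

\begin{coro}\label{cor:waring}
One has
\begin{equation}\label{eq:waring}
 \gamma(f;p)\leqslant\bigl(1+\lceil\log_2\log_2p\rceil\bigr)
 \Bigl(11+2304\,\frac{d^2}{p}\Bigr).
\end{equation}
\end{coro}

\begin{proof}
Let $n_i$ be the number of elements of $\F_p$ which are sums of $i$ values of $f$,
with $n_0=1$, and put $\Lambda=(p/(24d))^2$. The sequence $(n_i)$ is nondecreasing,
and \eqref{eq:sumset} gives $n_{i+1}\geqslant\min\{p/5,(\Lambda n_i)^{1/2}\}$. By
induction,
\[
 n_i\geqslant\min\{p/5,\Lambda^{1-2^{-i}}\}.
\]
Take $j=1+\lceil\log_2\log_2p\rceil$. As $\Lambda\leqslant p^2$, we have
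$\Lambda^{2^{-j}}\leqslant2$, and hence $n_j\geqslant\min\{p/5,\Lambda/2\}$. Also
$n_j\geqslant2$, because $d<p$. The Cauchy--Davenport inequality gives
$n_{tj}\geqslant\min\{p,t(n_j-1)+1\}$, which equals $p$ for
$t=\lceil2p/n_j\rceil$. This $t$ is at most $1+\max\{10,4p/\Lambda\}$.
\end{proof}

For $d\leqslant K\sqrt p$, the bound $\gamma(f;p)\ll d$ is thus replaced by
$\gamma(f;p)\ll_K\log\log p$.

\subsection{Method of proof}
As in \cite{ENR}, we let both coordinates of the graph move. If
$\nu(A;b)\geqslant r$, then each of the $p$ curves $Y=f(X+a)+b$, with $a\in\F_p$,
passes through at least $r$ points of the grid $\F_p\times A$. We have to bound
the number of such curves.We follow the scheme by which Lewko \cite{Lewko} recently extended the
Szemer\'edi--Trotter theorem to arbitrary fields, in the form also used by Miao
and Xie \cite{MX}. There the lines are lifted to three-space by their slope, and
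an auxiliary polynomial is made to vanish on the lifts. Its factors are then
separated according to whether the derivation along the lifts annihilates them.
Derivatives serve in a similar way as additional interpolation variables in the
list-decoding work \cite{BCPZZ}. We use no theorem from these papers, and we
prove all that we need.

\subsubsection{}
Two points are specific to graphs of large degree. The first is the choice of the
third coordinate. We take $U=X+a$ rather than the slope. All derivatives of the
curve are then polynomials in $U$ of degree less than $d$. Vanishing to order $m$
on every curve through a point of the grid becomes one polynomial identity in
$U$, and it imposes only $O(m^2d)$ linear conditions. This is carried out in
Section~\ref{sec:interpolation}.

The second point is the characteristic. The degree of our auxiliary polynomial in
$X$ is usually much larger than $p$, which is excluded in
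\cite[Theorem~2.1]{MX}. Section~\ref{sec:count} bounds the number of lifted curves
on a surface with no reference to the degree in $X$. For the factors annihilated
by the derivation, this depends on a weighted degree inequality,
Lemma~\ref{lem:weight}, in which only the degree in $Y$ has to be less than $p$.

Section~\ref{sec:sums} deduces Theorems~\ref{thm:main} and~\ref{thm:hua}.
Section~\ref{sec:examples} examines the hypotheses and compares the estimates
with what is known for monomials.

\section{Translated graphs and their lifts}\label{sec:lifts}

In Sections~\ref{sec:lifts} and~\ref{sec:count}, and in
\S\ref{subsec:interpolation}, we fix $f\in\F_p[X]$ of degree $d$ with
$2\leqslant d<p$. We write $f_i$ for its coefficients and put $c=df_d$. Thus
$c\ne0$, and $f'(U)=cU^{d-1}+\cdots$.

\subsection{Restriction to a lifted curve}
For $(a,b)\in\F_p^2$, put
\[
 g_{a,b}(X)=f(X+a)+b.
\]
These $p^2$ polynomials are distinct. Indeed, the coefficient of $X^{d-1}$ in
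$g_{a,b}$ is $ca+f_{d-1}$. It determines $a$, and the constant coefficient then
determines $b$.

For $P\in\F_p[X,Y,U]$, we define its restriction to the lifted curve of index
$(a,b)$ by
\begin{equation}\label{eq:restriction}
 P_{a,b}(X)=P\bigl(X,\,g_{a,b}(X),\,X+a\bigr)\in\F_p[X].
\end{equation}
The map $P\mapsto P_{a,b}$ is a ring homomorphism, and
\begin{equation}\label{eq:restriction-degree}
 \deg P_{a,b}\leqslant\deg_XP+d\deg_YP+\deg_UP.
\end{equation}
The equation $P_{a,b}=0$ always means that the polynomial is zero, and not merely
that it vanishes on $\F_p$.

\subsection{The derivation along the curves}
Consider the derivation
\begin{equation}\label{eq:D}
 \D=\frac{\partial}{\partial X}+f'(U)\frac{\partial}{\partial Y}
    +\frac{\partial}{\partial U}
\end{equation}
of $\F_p[X,Y,U]$. To straighten it, we introduce variables $Z_1,Z_2$ and put
\begin{equation}\label{eq:tilde}
 \widetilde P(X,Z_1,Z_2)=P\bigl(X,\,f(X+Z_1)+Z_2,\,X+Z_1\bigr).
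\end{equation}
The map $P\mapsto\widetilde P$ is a ring isomorphism onto $\F_p[X,Z_1,Z_2]$. Its
inverse is given by $Z_1=U-X$ and $Z_2=Y-f(U)$. We have
$P_{a,b}(X)=\widetilde P(X,a,b)$.

\begin{lemm}\label{lem:derivation}
Let $P\in\F_p[X,Y,U]$.
\begin{enumerate}[(i)]
\item If $P_{a,b}=0$, then $(\D P)_{a,b}=0$.
\item If $\D P\ne0$, then $P$ does not divide $\D P$.
\item One has $\deg_Y\D P\leqslant\deg_YP$ and
$\deg_U\D P\leqslant\deg_UP+d-1$.
\end{enumerate}
\end{lemm}

\begin{proof}
By the chain rule, $\widetilde{\D P}=\partial\widetilde P/\partial X$. Setting
$(Z_1,Z_2)=(a,b)$ shows that $(\D P)_{a,b}$ is the derivative of $P_{a,b}$, which
gives (i). If $\partial\widetilde P/\partial X$ is nonzero, its degree in $X$ is
smaller than that of $\widetilde P$, so it is not a multiple of $\widetilde P$.
This gives (ii). Assertion (iii) is read from \eqref{eq:D}.
\end{proof}

\section{Counting lifted curves on a surface}\label{sec:count}

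We now bound the number of pairs $(a,b)$ for which a given nonzero polynomial
satisfies $P_{a,b}=0$. If $\D P\ne0$, the derivation supplies a second equation
and we eliminate $U$. If $\D P=0$, the surface $P=0$ may be a union of lifted
curves, and we bound its degrees in the parameters $(a,b)$ instead.

\subsection{Factors which are not annihilated}

\begin{prop}\label{prop:moving}
Let $P\in\F_p[X,Y,U]$ be irreducible with $\D P\ne0$. Put $D=\deg_YP$ and
$E=\deg_UP$. Then
\[
 \#\{(a,b)\in\F_p^2:P_{a,b}=0\}\leqslant D(2E+d).
\]
\end{prop}

\begin{proof}
We first find a nonzero $G\in\F_p[X,Y]$ which belongs to the ideal $(P,\D P)$ and
satisfies $\deg_YG\leqslant D(2E+d)$. If $E=0$, take $G=P$.

Suppose that $E\geqslant1$. By Gauss's lemma and
Lemma~\ref{lem:derivation}(ii), $P$ is irreducible in $\F_p(X,Y)[U]$ and does not
divide $\D P$ in that ring. Hence the resultant $G=\Res_U(P,\D P)$ is nonzero. It
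belongs to the ideal $(P,\D P)$ of $\F_p[X,Y,U]$ \cite[Chap.~IV, \S8]{Lang}. By
Lemma~\ref{lem:derivation}(iii), the Sylvester matrix has at most $2E+d-1$ rows,
and its entries have degree at most $D$ in $Y$. This gives the required bound for
$\deg_YG$.

If $P_{a,b}=0$, then $(\D P)_{a,b}=0$ by Lemma~\ref{lem:derivation}(i), and
therefore $G(X,g_{a,b}(X))=0$. Thus the distinct elements $g_{a,b}$ of the field
$\F_p(X)$ are roots of the nonzero polynomial $G\in\F_p(X)[Y]$. There are at most
$\deg_YG$ of them.
\end{proof}

\subsection{Factors which are annihilated}
In characteristic $p$, the kernel of $\D$ contains $U-X$, $Y-f(U)$ and all $p$th
powers. The next lemma shows that, as long as the degree in $Y$ stays below $p$,
no cancellation can make the degree in $U$ of an element of the kernel much
smaller than $d$ times its degree in $Y$.

\begin{lemm}\label{lem:weight}
Let $Q\in\F_p[X,Y,U]$ be nonzero, with $\D Q=0$ and $\deg_YQ<p$. Then every
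monomial $X^hY^jU^i$ occurring in $Q$ satisfies
\begin{equation}\label{eq:weight}
 i+(d-1)j\leqslant\deg_UQ.
\end{equation}
\end{lemm}

\begin{proof}
Give $X$, $Y$, $U$ the weights $0$, $d-1$, $1$. The derivation
\[
 \D_0=\frac{\partial}{\partial X}+cU^{d-1}\frac{\partial}{\partial Y}
\]
preserves the weight, and every term of $\D-\D_0$ lowers it strictly. Let $w$ be
the largest weight of a monomial of $Q$, and let $Q_0$ be the part of $Q$ of
weight $w$. The part of weight $w$ of the equation $\D Q=0$ is $\D_0Q_0=0$. Write
\[
 Q_0=\sum_{j=0}^Jh_j(X)\,Y^jU^{w-(d-1)j},\qquad h_J\ne0,\quad J<p.
\]
For $0\leqslant j<J$, the coefficient of $Y^jU^{w-(d-1)j}$ in $\D_0Q_0$ gives
\[
 h_j'+c(j+1)h_{j+1}=0.
\]
Here $c(j+1)\ne0$ in $\F_p$. If $h_0$ were zero, then $h_1,\ldots,h_J$ would be
zero in turn. Hence $h_0\ne0$, and $w\leqslant\deg_UQ$.
\end{proof}

\begin{prop}\label{prop:fixed}
Let $Q$ be as in Lemma~\ref{lem:weight}, with $\deg_UQ\leqslant E$. For every
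$B\subset\F_p$, one has
\[
 \#\{(a,b)\in\F_p\times B:Q_{a,b}=0\}\leqslant2E\,\#B+\frac{pE}{d-1}.
\]
\end{prop}

\begin{proof}
Under the substitution \eqref{eq:tilde}, the monomial $X^hY^jU^i$ becomes a
polynomial of degree $i+dj$ in $Z_1$ and of degree $j$ in $Z_2$. Since
$d\leqslant2(d-1)$, inequality \eqref{eq:weight} gives
\[
 \deg_{Z_1}\widetilde Q\leqslant2E,\qquad
 \deg_{Z_2}\widetilde Q\leqslant E/(d-1).
\]
The polynomial $\widetilde Q$ is nonzero. Let $G(Z_1,Z_2)$ be a nonzero coefficient
in its expansion in powers of $X$. If $Q_{a,b}=0$, then $G(a,b)=0$.

The leading coefficient of $G$ with respect to $Z_2$ vanishes for at most $2E$
values of $a$, and each of these contributes at most $\#B$ pairs. For any other
$a$, the polynomial $G(a,Z_2)$ is nonzero and has at most $E/(d-1)$ roots.
\end{proof}

\subsection{An arbitrary surface}

\begin{prop}\label{prop:count}
Let $P\in\F_p[X,Y,U]$ be nonzero, with $\deg_YP\leqslant D<p$ and
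$\deg_UP\leqslant E$. For every $B\subset\F_p$, one has
\begin{equation}\label{eq:count}
 \#\{(a,b)\in\F_p\times B:P_{a,b}=0\}
 \leqslant D(2E+d)+2E\,\#B+\frac{pE}{d-1}.
\end{equation}
\end{prop}

\begin{proof}
Write $P=QP_1\cdots P_s$, where the $P_i$ are irreducible with $\D P_i\ne0$, and
$Q$ is a constant times the product of the remaining irreducible factors. Then
$\D Q=0$ by the Leibniz rule. If $P_{a,b}=0$, then $Q_{a,b}=0$ or $(P_i)_{a,b}=0$
for some $i$, because $\F_p[X]$ is a domain. Every factor has degree at most $E$
in $U$, and the degrees in $Y$ add up to at most $D$. By
Proposition~\ref{prop:moving}, the $P_i$ together account for at most $D(2E+d)$
pairs. Proposition~\ref{prop:fixed} bounds the contribution of $Q$.
\end{proof}

\section{An auxiliary polynomial and the proof of the incidence bound}
\label{sec:interpolation}

\subsection{Interpolation}\label{subsec:interpolation}
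We impose the vanishing conditions at a point of the grid for all the curves
through it at once, by keeping the third coordinate as an indeterminate.

\begin{prop}\label{prop:interpolation}
Let $A\subset\F_p$. Let $m\geqslant1$ and $L,D\geqslant0$ be integers such that
\begin{equation}\label{eq:enough}
 (L+1)(D+1)>\tfrac32\,pm\,\#A,
\end{equation}
and put $E=md$. There is a nonzero $P\in\F_p[X,Y,U]$ with
\[
 \deg_XP\leqslant L,\qquad\deg_YP\leqslant D,\qquad\deg_UP\leqslant E,
\]
such that $(X-x)^m$ divides $P_{a,b}$ whenever $a,b,x\in\F_p$ satisfy
$g_{a,b}(x)\in A$.
\end{prop}

\begin{proof}
The polynomials with these degree bounds form a vector space of dimension
$(L+1)(D+1)(E+1)$ over $\F_p$. Let $T,V$ be indeterminates. For each
$(x,y)\in\F_p\times A$, we require that
\begin{equation}\label{eq:conditions}
 P\bigl(x+T,\ y+f(V+T)-f(V),\ V+T\bigr)\equiv0\pmod{T^m}
\end{equation}
in $\F_p[T,V]$.

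Write $f(V+T)-f(V)=T\Delta(T,V)$, so that $\deg_V\Delta\leqslant d-1$. In the
binomial expansion of a power of $y+T\Delta$, only the terms $T^l\Delta^l$ with
$l\leqslant j$ affect the coefficient of $T^j$. Hence the coefficient of $T^j$ on
the left side of \eqref{eq:conditions} has degree at most $E+j(d-1)$ in $V$. The
number of linear equations expressed by \eqref{eq:conditions} is therefore at most
\[
 \sum_{j=0}^{m-1}\bigl(E+1+j(d-1)\bigr)
 \leqslant m(E+1)+\tfrac12m^2d\leqslant\tfrac32\,m(E+1).
\]
There are $p\,\#A$ points $(x,y)$. By \eqref{eq:enough}, the system has fewer
equations than unknowns, and it has a nonzero solution $P$.

Suppose that $y=g_{a,b}(x)$ belongs to $A$, and put $V=x+a$ in
\eqref{eq:conditions}. Since
\[
 y+f(x+a+T)-f(x+a)=g_{a,b}(x+T),
\]
the left side becomes $P_{a,b}(x+T)$. It is thus divisible by $T^m$.
\end{proof}

\subsection{Proof of the incidence bound}

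\begin{proof}[Proof of Theorem~\ref{thm:incidence}]
Put $N=\#A$ and $B=\{b\in\F_p:\nu(A;b)\geqslant r\}$. We may assume that $B$ is
nonempty. Since $f$ takes each value at most $d$ times, we then have
\begin{equation}\label{eq:r}
 5N<r\leqslant p,\qquad r\leqslant dN.
\end{equation}
In particular $d\geqslant6$, so the preceding sections apply.

Each pair $(x,y)\in\F_p\times A$ determines one $b$ with $f(x)+b=y$. Hence
$r\,\#B\leqslant pN$. If $r^2\leqslant64d^2N$, this gives
$\#B\leqslant64\,d^2pN^2/r^3$, and the proof is complete. We suppose from now on
that
\begin{equation}\label{eq:r-large}
 r^2>64d^2N,
\end{equation}
which implies $d<r/8$. Choose
\[
 D=\Bigl\lfloor\frac{5pN}{r}\Bigr\rfloor,\qquad
 m=\Bigl\lceil\frac{3dD}{r}\Bigr\rceil,\qquad
 E=md,\qquad
 L=\Bigl\lceil\frac{rm}{3}\Bigr\rceil-1.
\]
By \eqref{eq:r}, we have $5\leqslant D<p$ and $m\geqslant1$. Moreover
$dpN/r^2\geqslant1$, so that \eqref{eq:r} and \eqref{eq:r-large} give
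\begin{equation}\label{eq:mE}
 m\leqslant\frac{16\,dpN}{r^2},\qquad
 E\leqslant\frac{16\,d^2pN}{r^2}<\frac p4.
\end{equation}
Condition \eqref{eq:enough} holds, because
\[
 (L+1)(D+1)>\frac{rm}{3}\cdot\frac{5pN}{r}=\frac53\,pmN.
\]
Let $P$ be given by Proposition~\ref{prop:interpolation}.

Fix $(a,b)\in\F_p\times B$. Translation by $a$ permutes $\F_p$, so there are
$\nu(A;b)\geqslant r$ elements $x$ with $g_{a,b}(x)\in A$. The polynomial $P_{a,b}$
vanishes to order at least $m$ at each of them. On the other hand, by
\eqref{eq:restriction-degree},
\[
 \deg P_{a,b}\leqslant L+dD+E<\frac{rm}{3}+\frac{rm}{3}+\frac{rm}{8}<rm.
\]
Thus $P_{a,b}=0$ for all $p\,\#B$ pairs $(a,b)\in\F_p\times B$.

We apply Proposition~\ref{prop:count}. Using $d\leqslant E$, $2E<p/2$ and
$E/(d-1)\leqslant2m$, we obtain
\[
 p\,\#B\leqslant3DE+\frac p2\,\#B+2pm.
\]
Together with \eqref{eq:mE}, this yields
\[
 \#B\leqslant\frac{6DE}{p}+4m
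 \leqslant\frac{480\,d^2pN^2}{r^3}+\frac{64\,dpN}{r^2}.
\]
Since $r\leqslant dN$, the last term is at most $64\,d^2pN^2/r^3$. This proves
\eqref{eq:incidence}.
\end{proof}

\section{Estimates for complete exponential sums}\label{sec:sums}

\subsection{Prime moduli}
We choose an interval which receives at most half of the values of $f$, and we
center it at the argument of the sum. For $z\in\R$, let $\|z\|$ be the distance
from $z$ to the nearest integer.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[
 \xi=\min\Bigl\{\frac p{20},\ \frac{p^2}{26^3d^2}\Bigr\},\qquad
 N=\max\{1,\lfloor\xi\rfloor\},
\]
so that $N\geqslant\xi/2$. Every interval $I$ of length $N$ satisfies
\begin{equation}\label{eq:half}
 \#\{x\in\F_p:f(x)\in I\}\leqslant p/2.
\end{equation}
If $\xi<1$, this holds because $N=1$ and $d\leqslant p/2$. Otherwise
$N\leqslant\xi$, and both terms on the right of \eqref{eq:interval} are at most
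$p/2$.

Choose $\theta\in\R$ with $S(f;p)=|S(f;p)|\,e(\theta/p)$. Let $I$ be the image of
the $N$ integers in $(\theta-N/2,\theta+N/2]$. If $f(x)\notin I$, every integer
representing $f(x)$ is at distance at least $N/2$ from $\theta$, so that
$\|(f(x)-\theta)/p\|\geqslant N/(2p)$. We have
$1-\cos2\pi z=2\sin^2\pi z\geqslant8\|z\|^2$. Hence, by \eqref{eq:half},
\[
 p-|S(f;p)|=\sum_{x\in\F_p}\Bigl(1-\cos\frac{2\pi(f(x)-\theta)}{p}\Bigr)
 \geqslant\frac p2\cdot8\Bigl(\frac N{2p}\Bigr)^2=\frac{N^2}{p}.
\]
It follows that
\[
 \eta(f)\geqslant\frac{\xi^2}{4p^2}
 =\min\Bigl\{\frac1{1600},\ \frac{p^2}{4\cdot26^6\,d^4}\Bigr\}.
\]
Since $4\cdot26^6<2^{31}$, this gives \eqref{eq:main}.
\end{proof}

\subsection{Prime powers}
For a prime $p$, let $H(d,p)$ be the supremum in \eqref{eq:H} restricted to the
moduli $q=p^m$ with $m\geqslant0$. Thus $H(d,p)\geqslant1$. For $m\geqslant1$, the
condition on $f$ is that it has degree at most $d$ and is nonconstant as a
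polynomial modulo $p$. If $q=\prod p^{m_p}$, the Chinese remainder theorem gives
$S(f;q)=\prod S(u_pf;p^{m_p})$ for certain integers $u_p$ prime to $p$. Therefore
\begin{equation}\label{eq:product}
 H(d)\leqslant\prod_pH(d,p).
\end{equation}

\subsubsection{}
For small primes we use two results of Cochrane \cite{Cochrane}. They state that a
primitive polynomial $f\in\Z[X]$ of degree $d$ satisfies
$|S(f;p^m)|\leqslant2.815\,p^{m(1-1/d)}$ for every prime power $p^m$, and that
$2.815$ may be replaced by $p^{2/(p+1)+1/p}$ when $5\leqslant p\leqslant2d-1$.

These apply to the polynomials occurring in $H(d,p)$. Indeed, we may assume that
$a_0=0$, and we may change the other coefficients by multiples of $p^m$. We first
make $a_d$ nonzero, and then make $a_1$ prime to every prime divisor of $a_d$ other
than $p$. The degree is then $d$, and $\gcd(a_1,\ldots,a_d)=1$. Consequently
\begin{equation}\label{eq:small-primes}
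 H(d,p)\leqslant2.815\quad(p=2,3),\qquad
 H(d,p)\leqslant p^{3/p}\quad(5\leqslant p<2d).
\end{equation}

\subsubsection{}
For the other primes, the case $m=1$ controls all the powers. This is the
classical reduction of Hua \cite{Hua}, and we include the form of it that we need.

\begin{lemm}\label{lem:powers}
Let $d\geqslant8$, let $p\geqslant2d$ be prime, and let $M\geqslant1$. Suppose that
$|S(g;p)|\leqslant Mp^{1-1/d}$ for every nonconstant $g\in\F_p[X]$ of degree at
most $d$. Then $H(d,p)\leqslant M$.
\end{lemm}

\begin{proof}
We prove $|S(f;p^m)|\leqslant Mp^{m(1-1/d)}$ by induction on $m\geqslant1$, for all
$f\in\Z[X]$ of degree at most $d$ which are nonconstant modulo $p$. The case $m=1$
is the hypothesis. Let $m\geqslant2$. For $0\leqslant\alpha<p$, let $S_\alpha$ be
the part of $S(f;p^m)$ with $x\equiv\alpha\pmod p$. From
\[
 f(y+p^{m-1}z)\equiv f(y)+p^{m-1}zf'(y)\pmod{p^m},
\]
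we see by summing over $z$ that $S_\alpha=0$ unless $f'(\alpha)\equiv0\pmod p$.
Since $d<p$, the reduction of $f'$ is a nonzero polynomial. The multiplicities
$k_\alpha$ of its roots $\alpha$ in $\F_p$ satisfy $\sum k_\alpha\leqslant d-1$.

For such a root, write $f(\alpha+pY)-f(\alpha)=p^\sigma g(Y)$, where $g\in\Z[Y]$ is
nonzero modulo $p$. Then $\sigma\geqslant1$, and $g$ is nonconstant modulo $p$
because $g(0)=0$. The Taylor coefficient of $f$ of order $k_\alpha+1$ at $\alpha$
is prime to $p$, so $\sigma\leqslant k_\alpha+1$. If $\sigma<m$, the induction
hypothesis gives
\[
 |S_\alpha|=p^{\sigma-1}|S(g;p^{m-\sigma})|
 \leqslant Mp^{\sigma/d-1}p^{m(1-1/d)}.
\]
If $\sigma\geqslant m$, then $|S_\alpha|=p^{m-1}$, and the same upper bound holds.
It remains to show that
\begin{equation}\label{eq:roots}
 \sum_\alpha p^{(k_\alpha+1)/d-1}\leqslant1.
\end{equation}
The function $\varphi(k)=p^{(k+1)/d-1}/k$ has a convex logarithm on $[1,d-1]$. We
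have $\varphi(d-1)=1/(d-1)$. Since $(2d)^{2/d}\leqslant2$ for $d\geqslant8$, we
also have $\varphi(1)\leqslant(2d)^{2/d-1}\leqslant1/d$. Thus
$\varphi\leqslant1/(d-1)$ on the whole interval, and \eqref{eq:roots} follows from
$\sum k_\alpha\leqslant d-1$.
\end{proof}

\subsection{Proof of the bound for Hua's constant}

\begin{proof}[Proof of Theorem~\ref{thm:hua}]
Put $c_0=2^{-31}$. Each $H(d)$ is finite by \eqref{eq:stechkin}, so we may assume
that $d\geqslant8$ and $c_0d\geqslant3\log d$. Put
\[
 p_0=\bigl(3c_0^{-1}d^3\log d\bigr)^{1/2}.
\]
Then $2d\leqslant p_0\leqslant d^2$. Let $p\geqslant2d$ be prime, and let
$g\in\F_p[X]$ be nonconstant of degree at most $d$.

If $p>d^3$, then \eqref{eq:weil} gives
$|S(g;p)|\leqslant p^{5/6}\leqslant p^{1-1/d}$. If $p_0\leqslant p\leqslant d^3$,
then
\[
 c_0\min\Bigl\{1,\frac{p^2}{d^4}\Bigr\}\geqslant\frac{3\log d}{d}
 \geqslant\frac{\log p}{d},
\]
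and Theorem~\ref{thm:main} gives
$|S(g;p)|\leqslant p(1-(\log p)/d)\leqslant p^{1-1/d}$. By
Lemma~\ref{lem:powers}, $H(d,p)=1$ for all $p\geqslant p_0$. For
$2d\leqslant p<p_0$, the same lemma and the trivial bound give
$H(d,p)\leqslant p^{1/d}$.

Combining these estimates with \eqref{eq:product} and \eqref{eq:small-primes}, we
obtain
\[
 \log H(d)\leqslant2\log2.815+3\sum_{p<2d}\frac{\log p}{p}
 +\frac1d\sum_{p<p_0}\log p.
\]
By the theorems of Mertens and Chebyshev, the first sum is $O(\log d)$ and the
second is $O(p_0)$. Since $p_0/d\ll\sqrt{d\log d}$, this proves \eqref{eq:hua}.
\end{proof}

\section{Examples and limits of the estimates}\label{sec:examples}

\subsection{Monomials}
For a monomial, Theorem~\ref{thm:incidence} contains the classical bound for the
intersection of a multiplicative subgroup with a translate, due to Garc\'ia and
Voloch \cite{GV}; see also \cite{HBK}.

\begin{exem}\label{ex:subgroup}
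Let $p-1=dt$, let $f=X^d$, and let $A$ be the subgroup of order $t$ of
$\F_p^\times$. For $b\ne0$, put $k=\#\{h\in A:h+b\in A\}$. This number is unchanged
when $b$ is multiplied by an element of $A$. Thus there are at least $t$ elements
$b'$ with $\nu(A;b')\geqslant dk$. If $dk>5t$, then \eqref{eq:incidence} and
$p\leqslant2dt$ give $t\leqslant1088\,t^3/k^3$. In all cases,
\[
 k\leqslant\max\bigl\{5t/d,\ 11\,t^{2/3}\bigr\}.
\]
The second term dominates when $t\ll p^{3/4}$, which is the range of the classical
bound.
\end{exem}

\begin{exem}[The largest degrees]\label{ex:top}
Let $p\geqslant5$. For $f=X^{(p-1)/2}$, one has $S(f;p)=1+(p-1)\cos(2\pi/p)$, and
hence $\eta(f)\leqslant2\pi^2/p^2$. The saving in \eqref{eq:main} therefore has the
correct order at the upper end of its range.

For $f=X^{p-1}$, one has $|S(f;p)|^2=p^2-2(p-1)(1-\cos(2\pi/p))$, and hence
$\eta(f)\leqslant4\pi^2/p^3$. So the hypothesis $d\leqslant p/2$ of
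Theorem~\ref{thm:main} cannot be weakened to $d<p$.
\end{exem}

\subsection{The role of the prime field}
The inequalities $d<p$ and $D<p$ were used as comparisons with the characteristic,
in Section~\ref{sec:lifts} and in Lemma~\ref{lem:weight}. The results do not
survive if $p$ is replaced by the cardinality of an arbitrary finite field.

\begin{exem}\label{ex:subfield}
Let $\ell>5$ be prime, and consider $f=X^{\ell+1}$ over $\F_{\ell^2}$. All its
values lie in $A=\F_\ell$. The $\ell$ elements $b\in\F_\ell$ therefore satisfy
$\nu(A;b)=\ell^2$, whereas the right side of \eqref{eq:incidence}, with $p$ and $r$
replaced by $\ell^2$, remains bounded. Moreover, some nontrivial additive character
of $\F_{\ell^2}$ is trivial on $\F_\ell$. The corresponding sum equals $\ell^2$,
although the degree is only $\ell+1$.
\end{exem}

\subsection{What remains open for Hua's constant}

\begin{rema}\label{rem:lower}
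The monic polynomial $f=X(X-1)\cdots(X-d+1)$ takes values divisible by $q=d!$ at
all integers. Hence $S(f;q)=q$, and
\[
 H(d)\geqslant(d!)^{1/d}\geqslant d/\exp(1).
\]
In the proof of Theorem~\ref{thm:hua}, the primes below $2d$ contribute only a
power of $d$. The gap between this lower bound and \eqref{eq:hua} thus comes from
the primes between $2d$ and $p_0$, for which we still use the trivial estimate. If
one had $\eta(f)\geqslant(\log p)/d$ for all nonconstant $f$ of degree at most $d$
and all primes $p\geqslant C'd\log d$, with $C'$ absolute, the same proof would give
$H(d)\leqslant d^{O(1)}$. We do not prove this.
\end{rema}

\end{document}
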